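# Self-avoiding walk is ballistic on hyperbolic groups and on nonamenable linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Self-avoiding walk on a nonamenable transitive graph is conjectured to be ballistic and to have mean-field behaviour. We prove this for every Cayley graph of every non-elementary hyperbolic group, acylindrically hyperbolic group and nonamenable linear group. We also prove it for every nonamenable hyperbolic transitive graph. The proof adapts the separator method that Fujiwara and Sela used to study growth rates of groups.

## 1. Introduction

Let $X=(V,E)$ be an infinite, connected, locally finite, quasi-transitive simple graph, with graph metric $d$ and maximal degree $\Delta$. It is *nonamenable* if its Cheeger constant is positive.

Let $W_n(x,y)$ be the number of $n$-step self-avoiding walks (SAWs) from $x$ to $y$. Put $c_n(x)=\sum_yW_n(x,y)$ and $c_n=\max_xc_n(x)$. The connective constant $\mu=\lim c_n(x)^{1/n}$ exists and does not depend on $x$ [Ha]. Submultiplicativity gives $c_n\ge\mu^n$. The critical two-point function is the matrix $G=\sum_n\mu^{-n}W_n$. For matrices indexed by $V$, we write $\|\cdot\|$ for the operator norm on $\ell^2(V)$.

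We study the following statements, in which $C,\varepsilon>0$ are constants depending on $X$.

* **(A) Spectral gap.** $\|W_n\|\le Ce^{-\varepsilon n}\mu^n$.
* **(B) Ballisticity.** For large $n$, a uniform $n$-step SAW from $x$ ends within distance $\varepsilon n$ of $x$ with probability at most $e^{-\varepsilon n}$.
* **(C) Few polygons.** At most $Ce^{-\varepsilon n}\mu^n$ self-avoiding polygons of length $n$ pass through a given vertex.
* **(D) Bubble condition and decay.** $\sum_yG(x,y)^2\le C$ and $G(x,y)\le Ce^{-\varepsilon d(x,y)}$.
* **(E) Purely exponential growth.** $\mu^n\le c_n\le C\mu^n$.

Ballisticity and (E) are conjectured for all nonamenable transitive graphs [Hu, §1], and so is (C) [Gr, §3].

### Previous results

* Nachmias and Peres [NP] proved ballisticity and (E) under the perturbative condition $(\Delta-1)\varrho<\mu$, where $\varrho$ is the spectral radius. This covers graphs of small spectral radius or large girth.
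* Madras and Wu [MW] treated all but finitely many regular tilings of the hyperbolic plane; see also [Be]. Panagiotis [Pa] proved (B) and (C) for all these tilings, and (E) for all but two. A continuous model in $\mathbb H^d$ is treated in [BP].
* Hutchcroft [Hu] proved (B), (D) and (E), hence also (C), when $X$ has a transitive nonunimodular group of automorphisms.
* Lehner, Lindorfer and Panagiotis [LLP] proved (B), (C) and (E) for transitive graphs with infinitely many ends. They obtain sharper asymptotics for $c_n$ when no end is fixed.

These results leave the problem open for general Cayley graphs of one-ended hyperbolic groups, even surface groups.

### New results

**Theorem 1.** *Let $\Gamma$ be a finitely generated nonamenable group. Suppose that some finite-index subgroup has one of the following:*

*(a) an isometric action on a geodesic Gromov hyperbolic space with two independent loxodromic elements;*

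*(b) a finite-dimensional representation, over any field, whose image is not virtually solvable;*

*(c) an unbounded quasimorphism, for example a surjection onto $\mathbb Z$.*

*Then (A)–(E) hold for every Cayley graph of $\Gamma$. More generally, they hold whenever $\Gamma$ acts on $X$ with finitely many orbits and finite vertex stabilisers.*

The action in (a) need not be proper. The theorem covers all finitely generated acylindrically hyperbolic groups, including non-elementary hyperbolic groups, mapping class groups of closed surfaces of genus at least two, and $\mathrm{Out}(F_n)$ for $n\ge2$. It also covers all finitely generated nonamenable linear groups, such as $\mathrm{SL}_n(\mathbb Z)$ for $n\geq 2$.

**Theorem 2.** *Statements (B)–(E) hold for every nonamenable Gromov hyperbolic transitive graph. Statements (A)–(E) hold for every unimodular, nonamenable, Gromov hyperbolic quasi-transitive graph.*

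We do not prove the conjecture for all nonamenable graphs. For instance, our method does not apply to torsion groups.

### Method

Fujiwara and Sela [FS, §2] concatenate arbitrary group elements by inserting *separators*, chosen from a fixed finite set so as to prevent cancellation. They discard the pieces that would make a product ambiguous, and compare the number of long products with the growth rate.

We do this with self-avoiding walks that have extremal endpoints, which we call bridges. The outcome is a bound on the total critical weight of irreducible bridges, analogous to Kesten's relation on $\mathbb Z^d$ [Ke]. We interlace the separators with random walk steps, so nonamenability converts this bound into an operator norm bound for all bridges. A decomposition in the style of Hammersley and Welsh [HW] then passes from bridges to all walks.

The general plan of controlling bridges first also appears in [Hu]. Our separators for linear groups are modelled on [AMS].

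### Conventions

Norms of nonnegative matrices take values in $[0,\infty]$. They are monotone in the entries and continuous under increasing limits. For a set $\mathcal W$ of SAWs, put
$$[\mathcal W](x,y)=\sum_{w\in\mathcal W,\ w:x\to y}\mu^{-|w|}.$$
Subscripts $\le n$ and $>n$ restrict the lengths of the walks in such sums.

Let $\Gamma$ act on $X$ with orbit representatives $o_1,\dots,o_k$. The action is *unimodular* if $|\Gamma_xy|=|\Gamma_yx|$ for all $x,y$ in the same orbit. Actions with finite stabilisers are unimodular. For a unimodular action, the mass transport principle [LP, §8.2] gives numbers $\omega_i>0$ such that
$$\sum_i\omega_i\sum_yF(o_i,y)=\sum_i\omega_i\sum_yF(y,o_i)$$
for every $\Gamma$-invariant $F\ge0$. By the Schur test there is therefore a constant $C_0$ such that, for all such $F$,
$$\|F\|\le C_0\max_x\sum_yF(x,y).\tag{1}$$

## 2. Separators

Let $\Gamma$ act quasi-transitively on $X$, and fix $o\in V$. For a subadditive function $\ell:\Gamma\to\mathbb R$, define the *cancellation*
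$$\kappa(g,h)=\ell(g)+\ell(h)-\ell(gh)\ge0.$$
The function $\ell$ may be asymmetric and may take negative values. It always satisfies $\ell(g)+\ell(g^{-1})\ge\ell(1)\ge0$.

**Definition.** The action *has separators* if there are a subadditive $\ell$, a number $K>0$ and a finite set $T\subset\Gamma$ such that:

* **(S0)** $|\ell|\le K$ on the stabiliser $\Gamma_o$, and $|\ell(g^{-1})|\le C(|\ell(g)|+1)$ for some $C$ and all $g$.
* **(S1)** $\ell(t)\ge5K$ for all $t\in T$.
* **(S2)** For any $g,g',h,h'\in\Gamma$, there is $t\in T$ for which $\kappa(g,t),\kappa(g',t),\kappa(t,h),\kappa(t,h')$ are all at most $K$.
* **(S3)** If $t\in T$, $\kappa(g,t)\le K$ and $\kappa(t,h)\le3K$, then $\kappa(g,th)\le2K$.

**Theorem 3.** *If $X$ is nonamenable and admits a unimodular quasi-transitive action with separators, then (A)–(E) hold.*

We prove Theorem 3 in §§3–6. First we construct separators in three situations.

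**Hyperbolic actions.** Suppose that $\Gamma$ acts as in (a) on a space $Y$, and that $\Gamma_o$ has bounded orbits in $Y$. Fix $y_0\in Y$ and put $\ell(g)=d_Y(y_0,gy_0)$. In terms of Gromov products at $y_0$,
$$\kappa(g,h)=2(g^{-1}y_0\,|\,hy_0).$$
Choose $\delta>0$ so that $(x|z)\ge\min\{(x|y),(y|z)\}-\delta$ for all points $x,y,z$.

Take five pairwise independent loxodromics $a_1,\dots,a_5$. There is a constant $D$ bounding $(a_i^ny_0|a_j^ny_0)$ for all $i\ne j$ and $n\in\mathbb Z$. Take $K\ge2(D+\delta)$ large enough for (S0). Then let $T=\{a_1^n,\dots,a_5^n\}$, with $n$ large enough for (S1).

By hyperbolicity, each of the four conditions in (S2) excludes at most one element of $T$, so (S2) holds. Under the hypotheses of (S3),
$$(ty_0|thy_0)=\ell(t)-\tfrac12\kappa(t,h)>K,\qquad (g^{-1}y_0|ty_0)\le K/2.$$
Hence $(g^{-1}y_0|thy_0)\le K/2+\delta\le K$, which is (S3).

**Projective representations.** Suppose that $\Gamma_o$ is finite and that $\Gamma$ has a representation in $\mathrm{PGL}_n(k)$, where $k$ is a local field and $n\ge2$. Assume that the image is Zariski connected, acts irreducibly, and contains a proximal element $a$. Proximality implies that suitably scaled powers of $a$ converge to a rank-one matrix $v\otimes\varphi$.

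Use the Euclidean norm on $k^n$, or the maximum norm if $k$ is non-archimedean, and put
$$\ell(g)=\log\|g\|-\tfrac1n\log|\det g|.$$
This is well defined and subadditive, and $0\le\ell(g^{-1})\le(n-1)\ell(g)$.

Choose $h_1,\dots,h_{4n}\in\Gamma$ so that any $n$ of the vectors $h_iv$ are independent, and likewise any $n$ of the covectors $\varphi h_i^{-1}$. This can be done inductively. By irreducibility, each step excludes finitely many proper Zariski closed subsets of the image, and these cannot cover a Zariski connected group.

Put $E_i=h_iv\otimes\varphi h_i^{-1}$. By equivalence of norms there is $\epsilon\in(0,1)$ such that, for every matrix $g$, each of the inequalities
$$\|gE_i\|\ge2\epsilon\|g\|\|E_i\|,\qquad \|E_ig\|\ge2\epsilon\|g\|\|E_i\|$$
fails for at most $n-1$ indices $i$.

Take $K\ge\log(1/\epsilon)$ large enough for (S0), and let $T$ consist of the elements $t_i=h_ia^jh_i^{-1}$. After scaling, $t_i\to E_i$ as $j\to\infty$. So (S1) and (S2) hold for large $j$. Finally,
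$$\kappa(g,th)-\kappa(g,t)=\log\frac{\|gt\|\,\|th\|}{\|gth\|\,\|t\|}.$$
Numerator and denominator agree when $t$ has rank one. Thus for $t=t_i$ this expression tends to zero as $j\to\infty$, uniformly over all $g,h$ satisfying the hypotheses of (S3). So (S3) holds for large $j$.

**Quasimorphisms.** Let $q$ be a nonzero homogeneous quasimorphism that vanishes on $\Gamma_o$ and has defect at most $D>0$. Then $\ell=q+D$ is subadditive and $\kappa\le2D$. Take $K=2D$ and $T=\{t\}$, where $q(t)\ge5K$.

**Proof of Theorem 1 from Theorem 3.** The graph $X$ is quasi-isometric to $\Gamma$, so it is nonamenable. Finite-index subgroups still act quasi-transitively with finite stabilisers. Case (a) is the first construction above. Case (c) is the third, after homogenising.

For (b) we use the following result from the proof of the Tits alternative ([Ti, §4]; see also [BG, Theorem 4.3]). A finitely generated linear group that is not virtually solvable has a finite-index subgroup with an irreducible projective representation, of dimension $n\ge2$ over a local field, whose image is Zariski connected and contains a proximal element. So the second construction applies. ∎

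**Proof of Theorem 2 from Theorem 3.** The transitive nonunimodular case is [Hu]. Suppose that $\mathrm{Aut}(X)$ is unimodular. By Gromov's classification [CCMT, §3], its cobounded action on $X$ is lineal, focal or of general type.

In the lineal case $X$ is quasi-isometric to a line, contrary to nonamenability. In the focal case the Busemann quasicharacter is a nonzero homogeneous quasimorphism vanishing on vertex stabilisers, so the third construction applies. In the remaining case the first construction applies. ∎

The next lemma shows that local control of cancellation gives global control.

**Lemma 4.** *Let $h_0,\dots,h_k\in\Gamma$ and $t_1,\dots,t_k\in T$, with $k\ge1$. Suppose that $\kappa(h_0,t_1)\le K$, that $\kappa(t_i,h_i)\le K$ for $1\le i\le k$, and that $\kappa(t_ih_i,t_{i+1})\le K$ for $1\le i<k$. Then*
$$\ell(h_0t_1h_1\cdots t_kh_k)\ge\sum_{i=0}^k\ell(h_i)+2Kk.$$

*Proof.* Put $w_i=h_it_{i+1}\cdots t_kh_k$. We show by downward induction that $\kappa(t_i,w_i)\le3K$. This holds for $i=k$. If it holds for $i+1$, then (S3) gives $\kappa(t_ih_i,t_{i+1}w_{i+1})\le2K$. Therefore
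$$\ell(t_iw_i)\ge\ell(t_i)+\ell(h_i)+\ell(t_{i+1}w_{i+1})-3K\ge\ell(t_i)+\ell(w_i)-3K,$$
which completes the induction.

The first of these inequalities and (S1) give
$$\ell(t_iw_i)\ge\ell(h_i)+\ell(t_{i+1}w_{i+1})+2K.$$
We also have $\ell(t_kw_k)\ge\ell(h_k)+4K$. By (S3), $\ell(w_0)\ge\ell(h_0)+\ell(t_1w_1)-2K$. Summing proves the lemma. ∎

## 3. Gluing bridges

From now on we assume the hypotheses of Theorem 3.

### Heights and constants

Choose an integer $r_0\ge 0$ such that every vertex is within distance $r_0$ of $\Gamma o$. Write $|g|=d(o,go)$.

The set $\{g:|g|\le2r_0+1\}$ is a finite union of cosets of $\Gamma_o$, and every $g$ is a product of at most $|g|+1$ of its elements. Hence $|\ell(g)|\le C(|g|+1)$.

For $p,q\in\Gamma$, define *height functions* on $V$ by
$$f_p^+(x)=\sup_{d(go,x)\le r_0}\ell(p^{-1}g),\qquad f_q^-(x)=\sup_{d(go,x)\le r_0}\ell(g^{-1}q).$$
They satisfy $f^\pm_{\gamma p}(\gamma x)=f^\pm_p(x)$ and
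$$\ell(p^{-1}q)\le f_p^+(x)+f_q^-(x).\tag{2}$$
There is a constant $\Lambda>0$ such that all height functions are $\Lambda$-Lipschitz and
$$|f_p^+(x)-\ell(p^{-1}g)|,\ \ |f_q^-(x)-\ell(g^{-1}q)|\ \le\ \Lambda\,(d(x,go)+1)\tag{3}$$
for all $p,q,g,x$.

Join distinct points of $\Gamma o$ whose distance is at most $2r_0+1$. This gives a connected regular graph quasi-isometric to $X$, so it is nonamenable. By Kesten's criterion [LP, Ch. 6], its simple random walk matrix $\Pi$ satisfies $\|\Pi\|<1$. The matrix $\Pi$ is symmetric, and we extend it by zero to $V\times V$.

Put $M=\max_{t\in T}|t|$, and fix $m\ge1$ with
$$\|\Pi\|^m\Delta^{M+1}\le\frac1{4|T|}.\tag{4}$$
Set
$$M'=M+m(2r_0+1),\qquad H=\Lambda(M'+2).$$

### Exits, entrances and bridges

Let $A\subset V$ be finite. A vertex $x\in A$ is an *$R$-exit* of $A$ if there are $p\in\Gamma$ and a path of length at most $R$ from $x$ to some $y\in\Gamma o$, meeting $A$ only in its first vertex, such that
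$$f_p^+(y)\ge\max_Af_p^++H.$$
An *$R$-entrance* is defined in the same way, with some $f_q^-$ in place of $f_p^+$.

Both notions are $\Gamma$-invariant. Both are also **hereditary**: an exit or entrance of $A$ remains one for every subset of $A$ that contains it. Exits and entrances of a walk are those of its vertex set.

**Lemma 5.** *For each $h\ge0$ there is an integer $R(h)$ with the following property. If $x\in A$ and $f_p^+(x)\ge\max_Af_p^+-h$, then $A$ has an $R(h)$-exit within distance $R(h)$ of $x$. The same holds for $f_q^-$ and entrances.*

*Proof.* Choose $g$ with $d(go,x)\le r_0$. By (S1) and (S2), replacing $g$ by $gt$ for a suitable $t\in T$ increases $\ell(p^{-1}g)$ by at least $4K$. By (3), a bounded number of such replacements gives $y\in\Gamma o$ with $f_p^+(y)\ge f_p^+(x)+h+H$. The last vertex of $A$ on a geodesic from $x$ to $y$ is the required exit. For entrances, replace $g$ by $gt^{-1}$ instead. ∎

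An *$(R,r)$-bridge* is a SAW that starts at one of its $R$-entrances, ends at one of its $R$-exits, and has endpoints at distance at least $r$. Let $\mathcal B(R,r)$ be the set of these walks. Our main estimate is the following.

**Proposition 6.** *For every $R$, we have $\|[\mathcal B(R,r)]\|\to0$ as $r\to\infty$.*

The proof occupies the rest of this section and §4. Fix $R$ and put
$$C_R=\Lambda(R+M'+1),\qquad J=\lceil6C_R/K\rceil,\qquad r=2\bigl(R+(J+1)M'\bigr)+1.$$
Until the end of §4, *bridge* means $(R,r)$-bridge for this value of $r$. Let $b>J$ be an integer, to be chosen at the end of §4.

### Routes

Give a geodesic $\xi$ from $x\in\Gamma o$ to $y\in\Gamma o$ the $\Gamma$-invariant weight
$$\nu(\xi)=\frac{\Pi^m(x,y)}{\#\{\text{geodesics from }x\text{ to }y\}}.$$
Call $\xi$ *admissible* if $\nu(\xi)>0$ and $\xi$ runs from $o$ to $so$ for some $s\in\Gamma$ with $\ell(s)\ge-K$. For each admissible $\xi$, fix such an element $s(\xi)$.

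We claim that
$$\sum_{\xi\text{ admissible}}\nu(\xi)\ge\tfrac12.\tag{5}$$
The set $\mathcal E=\{(go,gso):g,s\in\Gamma,\ \ell(s)\ge0\}$ is $\Gamma$-invariant. Since $\ell(s)+\ell(s^{-1})\ge0$, it contains at least one ordering of each pair of points of $\Gamma o$. Mass transport and the symmetry of $\Pi$ give $\sum_{y:(o,y)\in\mathcal E}\Pi^m(o,y)\ge\frac12$. Each such $y$ equals $gso$ with $g\in\Gamma_o$ and $\ell(s)\ge0$, and then $\ell(gs)\ge-K$ by (S0). This proves (5).

A *route* is a sequence of consecutive paths
$$(\alpha,\tau_0,\xi_1,\tau_1,\dots,\xi_b,\tau_b,\beta)$$
in which $|\alpha|,|\beta|\le R$, each $|\tau_i|\le M$, and each $\xi_i$ is a geodesic between points of $\Gamma o$ with $\nu(\xi_i)>0$. Its *weight* is $\prod_i\nu(\xi_i)$. A route need not be self-avoiding. Its length is at most $L_b=2R+(b+1)M'$.

### The construction

For each $y\in\Gamma o$, fix $\hat y\in\Gamma$ with $\hat yo=y$. For each bridge $u$, fix the following witnesses:

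* an element $p$ and an exit path $\alpha$ from the end of $u$ to a vertex $y_+$;
* an element $q$ and an entrance path $\beta$, oriented from a vertex $y_-$ to the start of $u$.

Define
$$e(u)=\hat y_-,\qquad g(u)=\hat y_-^{-1}\hat y_+,\qquad a(u)=p^{-1}\hat y_+,\qquad a'(u)=\hat y_-^{-1}q.$$
By (3) and the Lipschitz property,
$$f_p^+-\ell(a(u)),\ \ f_q^--\ell(a'(u))\ \le\ \begin{cases}\Lambda-H&\text{on }u,\\ \Lambda R&\text{on }\alpha\cup\beta.\end{cases}\tag{6}$$
Applying (6) and (3) at $y_-$ gives
$$\ell(g(u))\ge\ell(a(u))-\ell(p^{-1}\hat y_-)\ge-\Lambda(R+1)\ge-C_R.\tag{7}$$

Let $N\ge1$, and consider the indices $0,1,\dots,N(b+1)$. Call the multiples of $b+1$ *bridge indices* and the others *free indices*.

An *input* consists of a bridge at each bridge index and an admissible geodesic at each free index. If index $i$ carries the bridge $u$, put $(g_i,a_i,a_i')=(g(u),a(u),a'(u))$. If it carries the geodesic $\xi$, put $(g_i,a_i,a_i')=(s(\xi),1,1)$.

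Set $t_0=1$. Use (S2) to choose $t_1,t_2,\ldots\in T$ successively so that
$$\kappa(t_{i-1}g_{i-1},t_i),\quad\kappa(a_{i-1},t_i),\quad\kappa(t_i,g_i),\quad\kappa(t_i,a_i')\quad\le\ K.\tag{8}$$
Put $\lambda_0=1$, $\rho_i=\lambda_ig_i$ and $\lambda_{i+1}=\rho_it_{i+1}$.

We join $\lambda_io$ to $\rho_io$ as follows. At a free index we use $\lambda_i\xi$. At a bridge index we use the translate of $\beta u\alpha$ by $\lambda_ie(u)^{-1}$. We join $\rho_io$ to $\lambda_{i+1}o$ by a geodesic, which has length at most $M$.

Discard the first $\beta$ and the last $\alpha$. The *output* is the resulting sequence of $N+1$ translated bridges joined by $N$ routes.

**Lemma 7.** *In the output, the bridges are pairwise disjoint and the routes are pairwise disjoint. A route meets a bridge only at the endpoint where the two are joined. Hence erasing loops within each route produces a SAW.*

*Proof.* For a bridge index $i$, let $Z_i$ be the vertex set of the translate of $\beta u\alpha$. For a free index $i$, let $Z_i$ be the vertex set of $\lambda_i\xi$ together with the two adjacent joining geodesics. These sets cover the output. Define
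$$\phi_i=f^+_{\rho_ia_i^{-1}}-\ell(a_i),\qquad\psi_i=f^-_{\lambda_ia_i'}-\ell(a_i').$$

At a bridge index, $\rho_ia_i^{-1}$ and $\lambda_ia_i'$ are the translates of $p$ and $q$. So (6) shows that $\phi_i,\psi_i\le\Lambda-H$ on the translated bridge. At a free index, every vertex of $Z_i$ is within distance $M'$ of both $\lambda_io$ and $\rho_io$. So (3) shows that $\phi_i,\psi_i\le H-\Lambda$ on $Z_i$. In both cases, $\phi_i,\psi_i\le C_R$ on all of $Z_i$.

Let $i<j$, and let $k_{ij}$ be the number of bridge indices strictly between $i$ and $j$. By (8), Lemma 4 applies to
$$a_i\rho_i^{-1}\lambda_ja_j'=a_it_{i+1}g_{i+1}\cdots g_{j-1}t_ja_j'.$$
Combining it with (2), (7) and admissibility gives, for every vertex $v$,
$$\phi_i(v)+\psi_j(v)\ge K(j-i)-C_Rk_{ij}.\tag{9}$$
Now $k_{ij}\le1+(j-i)/(b+1)$ and $b>2C_R/K$. So if $v\in Z_i\cap Z_j$, then $2C_R\ge K(j-i)/2-C_R$. Therefore
$$Z_i\cap Z_j\ne\emptyset\quad\Longrightarrow\quad|i-j|\le J<b.\tag{10}$$

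Suppose that a vertex of the bridge at index $k$ lies in $Z_i$ for some $i\ne k$. By (10), the index $i$ is free and no bridge index lies strictly between $i$ and $k$. Then (9) gives $K\le(\Lambda-H)+(H-\Lambda)=0$, which is false. So this bridge meets only its own paths $\alpha$ and $\beta$, and by definition it meets them only at the corresponding endpoints.

Finally, suppose that two different routes share a vertex $v$. By (10), they are the routes immediately before and after one bridge, and both occurrences of $v$ lie within $J$ indices of that bridge. Hence $v$ is within distance $R+(J+1)M'$ of both endpoints of the bridge. This contradicts the choice of $r$. ∎

## 4. Long bridges have small norm

To count outputs, we need to recognise where the routes were inserted. Random marks will let us do this.

For a SAW $\eta$ of positive length, let $\pi(\eta)$ be the total weight of the routes whose chronological loop erasure is $\eta$. The function $\pi$ is $\Gamma$-invariant and vanishes when $|\eta|>L_b$. Put
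$$S(x,y)=\sum_{\eta:x\to y}\pi(\eta).$$

Let $A_k$ be the matrix counting all paths of length at most $k$, so that $\|A_k\|\le\Delta^{k+1}$. Entrywise, $S\le A_RA_M(\Pi^mA_M)^bA_R$. By (4),
$$\|S\|\le\Delta^{2R+M+3}(4|T|)^{-b}.\tag{11}$$

Put $\vartheta(\eta)=\theta\,\pi(\eta)\mu^{|\eta|}$. Here $\theta=\theta(b)>0$ is chosen so small that, for every vertex $x$,
$$\sum_{\eta:\ d(x,\eta)\le r}\vartheta(\eta)\le\tfrac12.\tag{12}$$
This is possible by local finiteness and quasi-transitivity. Given a SAW, **mark** each of its subpaths $\eta$ of positive length independently with probability $\vartheta(\eta)$.

A *decomposition* of a SAW $w$ is an expression
$$w=u_0\eta_1u_1\cdots\eta_Nu_N,\qquad N\ge0,$$
in which the $u_j$ are bridges and the *links* $\eta_j$ have positive length.

A marked bridge is *reducible* if it has a decomposition with $N\ge1$ in which all links are marked. Let $\iota(u)$ be the probability that the bridge $u$ is not reducible. The function $\iota$ is $\Gamma$-invariant.

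**Lemma 8.** *For every SAW $w$,*
$$\sum_{\text{decompositions of }w}2^{-N}\prod_{j=0}^N\iota(u_j)\prod_{j=1}^N\vartheta(\eta_j)\le1.$$

*Proof.* To each decomposition, associate the event that:

1. every link is marked;
2. no $u_j$ is reducible;
3. for each $j$, every marked subpath passing within distance $r$ of the first vertex of $\eta_j$ is a link of the decomposition.

Conditions 2 and 3 are decreasing events that depend only on the marks of subpaths other than the links. By Harris's inequality [LP, Ch. 5] and (12), the probability of the event is at least the corresponding summand. So it suffices to show that these events are pairwise disjoint.

Suppose that the events occur for two different decompositions, and denote the second one with primes. Take the first $j$ for which $(u_j,\eta_{j+1})\ne(u_j',\eta_{j+1}')$, where a link may be absent at the end of $w$. Then $u_j$ and $u_j'$ start at the same time. Let them end at times $n$ and $n'$ respectively.

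If $n=n'$, condition 3 forces $\eta_{j+1}=\eta_{j+1}'$, contrary to the choice of $j$. So by symmetry we may assume that $n'<n$. If $n=|w|$, the primed decomposition shows that $u_j$ is reducible, contrary to condition 2. Hence $\eta_{j+1}$ exists and starts at $w(n)$.

Let $\eta_k'$ be the last primed link that starts before time $n$. Then $k\ge j+1$. This link starts at a time in $[n',n)$, so it is not an unprimed link. By condition 3, it stays at distance more than $r$ from $w(n)$.

It follows that $u_k'$ starts before time $n$, at distance more than $r$ from $w(n)$, and ends at time $n$ or later. Let $v$ be the part of $u_k'$ up to time $n$. It is an initial segment of the bridge $u_k'$ and a final segment of the bridge $u_j$. By heredity, $v$ is a bridge. Hence
$$u_j=u_j'\eta_{j+1}'\cdots\eta_k'v$$
is reducible, again contrary to condition 2. ∎

Define the invariant matrix
$$I(x,y)=\sum_{\text{bridges }u:x\to y}\iota(u)\mu^{-|u|}.$$
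The next lemma is the analogue of the counting step in [FS].

**Lemma 9.** *Every row sum of $I$ is at most $\theta^{-1}\Delta^{R+1}(2|T|)^{b+1}$.*

*Proof.* Fix $x$ and $n$, and put $\sigma=\sum_yI_{\le n}(x,y)$. Consider all inputs whose $N+1$ bridges start at $x$ and have length at most $n$. Give such an input the weight
$$\prod_u\iota(u)\mu^{-|u|}\prod_\xi\nu(\xi).$$
By (5), these inputs have total weight at least $\sigma^{N+1}2^{-bN}$. Define the weight of an output by the same formula. By invariance, an input and its output have the same weight.

An input can be recovered from its output together with the separators $t_i$ and the elements $e(u)$. Indeed, $\lambda_0=1$. If $\lambda_i$ is known, translating back recovers the input at index $i$. This determines $g_i$, and hence $\lambda_{i+1}$.

Each $e(u)$ equals $\hat y$ for some $y$ within distance $R$ of $x$. So each output comes from at most $|T|^{(b+1)N}\Delta^{(R+1)(N+1)}$ inputs.

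By Lemma 7, each output yields a SAW with a decomposition into $N+1$ bridges and $N$ links. This SAW starts within distance $R$ of $o$ and has length at most $(N+1)(n+L_b)$.

Multiply the inequality of Lemma 8 by $\mu^{-|w|}$, and sum over all SAWs $w$ satisfying these two bounds. Recall that $\mu^{-|\eta|}\vartheta(\eta)=\theta\pi(\eta)$, and that $\pi(\eta)$ is the total weight of the routes that erase to $\eta$. We obtain
$$\Bigl(\frac\theta2\Bigr)^N\frac{\sigma^{N+1}2^{-bN}}{|T|^{(b+1)N}\Delta^{(R+1)(N+1)}}\ \le\ \Delta^{R+1}\sum_{k\le(N+1)(n+L_b)}c_k\mu^{-k}.$$
The right side is $e^{o(N)}$, because $c_k^{1/k}\to\mu$. Take $N$-th roots, let $N\to\infty$, and then let $n\to\infty$. ∎

**Proof of Proposition 6.** Let
$$Q=C_0\theta^{-1}\Delta^{R+1}(2|T|)^{b+1}.$$
By (1) and Lemma 9, we have $\|I\|\le Q$ and $\|I_{>n}\|\to0$.

By (11), $Q\theta\|S\|\le C2^{-b}$, where $C$ depends on neither $b$ nor $\theta$. Fix $b>J$ so large that
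$$2Q\theta\|S\|\le\tfrac1{10}.$$

Let $B=[\mathcal B(R,r)]$. For each bridge $u$, the union bound gives
$$1\le\iota(u)+\sum_{\substack{\text{decompositions of }u\\N\ge1}}\ \prod_{j=1}^N\vartheta(\eta_j).\tag{13}$$
Multiplying by $\mu^{-|u|}$ and summing gives the entrywise inequality
$$B_{\le n}\le I+\sum_{N\ge1}(B_{\le n-1}\,\theta S)^NB_{\le n-1}.$$
We have $B_{\le0}=0$. If $\|B_{\le n-1}\|\le2Q$, then
$$\|B_{\le n}\|\le Q+2Q\sum_{N\ge1}10^{-N}\le2Q.$$
By induction, $\|B\|\le2Q$.

Now put $\zeta(n)=\|B_{>n}\|$ for real $n$. This function is bounded and nonincreasing, so it has a limit $\zeta(\infty)$. In any nonzero term of (13) with $|u|>n$, one of the $N+1$ bridges is longer than $(n-NL_b)/(N+1)$. Hence
$$\zeta(n)\le\|I_{>n}\|+\sum_{N\ge1}(N+1)10^{-N}\,\zeta\Bigl(\frac{n-NL_b}{N+1}\Bigr).$$
Dominated convergence gives $\zeta(\infty)\le\frac14\zeta(\infty)$, so $\zeta(\infty)=0$.

For $r'\ge r$ we have $[\mathcal B(R,r')]\le B_{>r'-1}$. The proposition follows. ∎

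## 5. From bridges to all walks

**Lemma 10.** *Let $\mathcal W$ be a set of SAWs that is closed under reversal and taking subpaths. Suppose that every member has an $R$-entrance, and choose $r\ge1$ with $\|[\mathcal B(R,r)]\|\le\frac12$. Call $w\in\mathcal W$ terminal if one of the following holds:*

* *$w$ starts at an $R$-entrance and has no $R$-exit at distance at least $r$ from its start;*
* *$w$ starts at an $R$-exit and has no $R$-entrance at distance at least $r$ from its start.*

*If $\mathcal T$ is the set of terminal walks, then $\|[\mathcal W]\|\le4\|[\mathcal T]\|^2$.*

*Proof.* Put $B=[\mathcal B(R,r)]$. Let $U$ and $U'$ be the matrices of the walks in $\mathcal W$ that start at an $R$-entrance and at an $R$-exit, respectively.

A nonterminal walk that starts at an entrance can be cut at an exit at distance at least $r$ from its start. By heredity, the first part is a bridge and the second part starts at an exit. Similarly, a nonterminal walk that starts at an exit splits into a reversed bridge and a walk that starts at an entrance. Thus
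$$U_{\le n}\le[\mathcal T]+BU'_{\le n},\qquad U'_{\le n}\le[\mathcal T]+B^{\mathsf T}U_{\le n}.$$
The truncated matrices have finite norms, so both norms are at most $2\|[\mathcal T]\|$. Letting $n\to\infty$ gives $\|U\|\le2\|[\mathcal T]\|$.

Finally, cutting an arbitrary member of $\mathcal W$ at an entrance gives $[\mathcal W]\le U^{\mathsf T}U$. ∎

**Proposition 11.** $\|G\|<\infty$.

*Proof.* We apply Lemma 10 twice. Each time, Proposition 6 supplies a suitable $r$.

*Step 1: flat walks.* Call a SAW *$L$-flat* if, for some $p\in\Gamma$, both $f_p^+$ and $f_p^-$ have oscillation at most $L$ on it. The set $\mathcal F_L$ of these walks is closed under reversal and subpaths.

Take $R=R(L)$. By Lemma 5, every vertex of an $L$-flat walk is within distance $R$ of an $R$-exit and of an $R$-entrance. So a terminal walk in $\mathcal F_L$ stays within distance $r+R$ of its start. Being self-avoiding, it has bounded length. Lemma 10 now gives
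$$\|[\mathcal F_L]\|<\infty\qquad\text{for every }L.$$

*Step 2: all walks.* Let $\mathcal W$ be the set of all SAWs, and take $R=R(0)$. Every SAW has an $R$-entrance by Lemma 5. By Step 1 and Lemma 10, it suffices to show that all terminal walks are $L$-flat for a single $L$. Below, $C$ denotes constants that do not depend on the walk.

Let $w$ be terminal of the first kind, starting at $x_0$. Choose $p$ with $d(po,x_0)\le r_0$. By Lemma 5, a vertex maximising $f_p^+$ on $w$ is within distance $R$ of an exit. It is therefore within distance $r+R$ of $x_0$. By (3), $f_p^+\le C$ on $w$.

Let $q$ and $y$ witness that $x_0$ is an entrance. For every vertex $x$ of $w$, (3) and (2) give
$$f_q^-(x)\le f_q^-(y)\le\ell(p^{-1}q)+C\le f_p^+(x)+f_q^-(x)+C.$$
Hence $f_p^+\ge-C$ on $w$.

By (3), it follows that $|\ell(p^{-1}g)|\le C$ whenever $d(go,w)\le r_0$. By (S0), $|\ell(g^{-1}p)|\le C$ for these $g$. Thus $|f_p^-|\le C$ on $w$, and $w$ is $L$-flat for a uniform $L$.

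Terminal walks of the second kind are treated in the same way, with the roles of $f^+$ and $f^-$ exchanged. ∎

## 6. Proof of Theorem 3

The remaining deductions from $\|G\|<\infty$ are of a standard kind; compare [MS, §1.5], [NP] and [Hu].

**(A).** An $n$-step SAW can be cut into $k+1$ possibly trivial pieces in $\binom{n+k}k$ ways. Hence
$$\binom{n+k}k\mu^{-n}\|W_n\|\le\|G\|^{k+1}.$$
Put $s=1/(2\|G\|)$, which lies in $(0,\frac12]$. Multiplying by $s^k$ and summing over $k\ge0$ gives
$$\|W_n\|\le2\|G\|(1-s)^{n+1}\mu^n.$$

**(B).** The number of $n$-step SAWs from $x$ that end within distance $\varepsilon n$ of $x$ is at most $\Delta^{\varepsilon n+1}\|W_n\|$. Since $c_n(x)=\mu^ne^{o(n)}$, statement (B) follows from (A) for small $\varepsilon$.

**(C).** The number of polygons of length $n$ through $x$ is at most $\sum_{y\sim x}W_{n-1}(x,y)\le\Delta\|W_{n-1}\|$.

**(D).** We have $\sum_yG(x,y)^2\le\|G\|^2$ and $G(x,y)\le\sum_{n\ge d(x,y)}\mu^{-n}\|W_n\|$.

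**(E).** For $0<z<1/\mu$, put $\chi_x(z)=\sum_nc_n(x)z^n$ and $\chi=\sum_i\chi_{o_i}$. Let $F(x,v)$ be the sum of $z^{|w|}$ over all SAWs $w$ that start at $x$ and visit $v$.

The row sums of $F$ are $(z\chi_x)'$. Its column sum $P_v$ is the generating function of ordered pairs of SAWs that start at $v$ and meet only at $v$. By mass transport, $P_v\le C(z\chi)'$.

Given two SAWs from $x$, cut both at the last vertex $v$ of the second walk that lies on the first. The two final parts meet only at $v$. Therefore, by (D),
$$\chi_x^2\le\sum_vG(x,v)^2P_v\le C(z\chi)'.$$
It follows that $\chi^2\le C(z\chi)'$. Since $z\le1$, this gives $-\bigl(1/(z\chi)\bigr)'\ge1/C$. Integrating from $z$ to $1/\mu$ yields
$$z\chi(z)\le\frac C{1/\mu-z}.$$

Put $a_k=c_k\mu^{-k}$. Taking $z=n/((n+1)\mu)$ with $n\ge1$ gives $\sum_{k\le n}a_k\le C(n+1)$. By submultiplicativity,
$$\sqrt{a_n}\le\sqrt{a_ka_{n-k}}\le\tfrac12(a_k+a_{n-k})\qquad(0\le k\le n).$$
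Averaging over $k$ shows that $a_n$ is bounded. This proves (E), and completes the proofs of Theorems 3, 1 and 2. ∎
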